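\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\title{Simple polar-symmetric Venn diagrams with 11 curves\\ and with every large prime number of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for every sufficiently large prime $n$ there is a simple $n$-Venn diagram with both $n$-fold rotational
symmetry and polar symmetry. Drawn on the sphere, it is preserved by $2n$ rotations, half of which exchange the inside
and the outside of the curves. This settles the problem of simple symmetric Venn diagrams for all but finitely many
primes, and does so with the largest possible rotation group. Published simple diagrams reach 23 curves with rotational
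symmetry (Dzoba, 2026) and seven curves with both symmetries. The proof cuts the required regions into boxes, leads all
the curves to every box through a thin random tube, and fills each box around the regions that the tube has used. We
also construct by hand a simple, monotone, polar-symmetric diagram with 11 curves, which answers a question of Ruskey
and Weston.
\end{abstract}

\section{Statement}
A family of $n$ Jordan curves meeting in finitely many points is an \emph{$n$-Venn diagram} if each of the $2^n$
patterns of insides and outsides occupies exactly one connected region. The diagram is \emph{simple} if every meeting
point is a transversal crossing of two curves, and \emph{symmetric} if a rotation through $2\pi/n$ permutes the curves
cyclically. Draw a symmetric diagram on the sphere, with the axis of rotation through the poles. It is
\emph{polar-symmetric} if it is also preserved by a half-turn that exchanges the poles.

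Symmetry forces $n$ to be prime \cite{Hen63,WW08}. Griggs, Killian and Savage built symmetric diagrams for all primes
\cite{GKS04}, and Killian, Ruskey, Savage and Weston modified them to have asymptotically at least half as many
crossings as a simple diagram \cite{KRSW04}. Whether simple ones exist for all primes is the main question of the
subject \cite{RSW06,RW05}. Examples are due to Gr\"unbaum and Edwards for $n=5,7$ \cite{Gru75,Gru92,Edw98}, to Mamakani
and Ruskey for $n=11,13$ \cite{MR12,MR14}, and to Dzoba for $n=17,19,23$ \cite{Dzo26}. Less is known about polar
symmetry. It occurs in simple diagrams with $n\le7$ \cite{Edw98}, but the survey of Ruskey and Weston asks for a
polar-symmetric 11-Venn diagram, simple or not \cite{RW05}. Mamakani and Ruskey proved that the class in which they
searched, the simple monotone diagrams with crosscut symmetry, has no polar-symmetric member for $n>7$ \cite{MR12}.

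\begin{theorem}\label{thm:main}
Simple polar-symmetric $n$-Venn diagrams exist for every sufficiently large prime $n$. A simple polar-symmetric
$11$-Venn diagram also exists, and can be taken monotone.
\end{theorem}

Section~\ref{sec:encoding} reduces the theorem to a drawing in one rectangle. Section~\ref{sec:method} develops the
method of filling boxes and treats $n=11$, and Section~\ref{sec:large} treats large $n$. Section~\ref{sec:properties}
shows that there are doubly exponentially many such diagrams, and that no further symmetry is possible when
$n\equiv1\pmod4$. The threshold in the proof is enormous, and the primes between 11 and that threshold are not covered.
We do not claim that the large diagrams are monotone.

\section{Encoding}\label{sec:encoding}
Let $n=2s+3\ge5$ be prime. Index the curves by $\mathbb Z_n$ and label a region by the word $x\in\{0,1\}^{\mathbb Z_n}$
with $x_i=1$ when it is inside curve $i$. The maps $(\rho x)_i=x_{i-1}$ and $(\tau x)_i=1-x_{-i}$ generate a dihedral
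group $\Gamma$ of order $2n$. Words in the same orbit are \emph{equivalent}. The action on nonconstant words is free,
because $n$ is prime and each $\rho^k\tau$ changes the parity of the number of ones. So there are $(2^{n-1}-1)/n$ classes
of nonconstant words, an odd number.

Put $D_j=(2j,2j+1)$ for $1\le j\le s$. A \emph{half-sector} is a rectangle with $2s$ simple arcs, the \emph{wires}
$2,\dots,n-2$, that run from its left side to its right side and meet in finitely many transversal double crossings.
Wires may turn back. Their ends, read upwards, are in the order $R=D_s\cdots D_1$ on the left and $R'=D_1\cdots D_s$ on
the right. A region gets the label with $x_{-1}x_0x_1=100$ and with $x_i=1$ when it is on the upper side of wire $i$.

\begin{proposition}\label{prop:encoding}
If each class of nonconstant words contains the label of exactly one region of some half-sector, then there is a simple
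polar-symmetric $n$-Venn diagram. If no wire turns back, the diagram is monotone.
\end{proposition}

\begin{proof}
Place four pieces side by side. They change the upward order of $n$ wires as follows:
\[
(-1,R,0,1)\to(-1,R',0,1)\to(-1,0,R',1)\to(-1,0,R,1)\to(1,-1,0,R).
\]
The first is the half-sector with three uncrossed wires added. In the second, wire $0$ descends across $R'$. The third
is the first turned through $\pi$, with wire $i$ renamed $-i$. In the fourth, wire $1$ descends across all the others.
Draw the second and fourth pieces centrally symmetric. The last order is the first with $2$ added to every name, so $n$
renamed copies close up on a cylinder. This gives $n$ Jordan curves, each going once around. The drawing is invariant
under a rotation and a half-turn, which act on labels as $\rho^2$ and $\tau$.

It remains to list the regions. In the second piece, each crossing ends a region of the preceding half-sector and
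begins one of the following half-sector. The same is true in the fourth piece, with two exceptions. The top crossing
begins the top region of the half-sector after next, and the bottom crossing ends the bottom region of the half-sector
before last. Thus each region other than $0^n$ and $1^n$ contains exactly one region of exactly one of the $2n$
half-sectors, and every word labels exactly one region. If no wire turns back, every nonconstant region has a neighbour
above it and one below it, which is monotonicity.
\end{proof}

\paragraph{Tilings.} Cut a nonconstant cyclic word in the middle of each occurrence of $01$, as in \cite{GKS04}. Each
part is $1^a0^b$ with $a,b\ge1$. By the parities of $a$ and $b$, it is in exactly one way a concatenation of the blocks
\[
00,\quad10,\quad11\quad\text{(dominoes)},\qquad100,\quad110\quad\text{(trominoes)}.
\]
No block contains $01$, so the whole word has exactly one such factorization. (These five words are a standard example
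of a code \cite{BPR10}.) The positions of the blocks form a \emph{tiling} of $\mathbb Z_n$, with an odd number of
trominoes. The set of blocks is closed under reversal combined with complementation, so $\Gamma$ acts on tilings.

From each orbit of tilings choose one with a tromino on $(-1,0,1)$. A tiling preserved by a reflection has a tromino
centred on the axis, and in that case we choose it $\tau$-invariant. For each chosen tiling, and for its image under
$\tau$ if that is different, the words with that tiling and $x_0=0$ form a \emph{half-box}. Since $\tau$ flips $x_0$, the
union $\F$ of the half-boxes contains exactly one word of every class.

\paragraph{Boxes and sweeps.} A \emph{box} is a set of words in which some coordinates are fixed and the rest vary
independently in \emph{factors}. A \emph{short} factor is one coordinate. A \emph{long} factor is two adjacent
coordinates with values $00,10,11$, and a \emph{run} is a set of long factors in consecutive positions. Each factor is a
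path with one or two steps. We may call either end its \emph{bottom} and the other its \emph{top}. The two \emph{poles}
of the box have all factors at the bottom or all at the top. An \emph{order} is a list of the factors, and stands for the
path from the bottom pole to the top pole that raises them one after another. We write $\bar w$ for the reverse of a list
$w$.

A \emph{sweep} $\sigma\to\omega$ leads from one order to another by repeatedly swapping two consecutive steps of
different factors, so that each swap brings a word not visited before onto the path. It \emph{fills} the set of words
visited. Drawn with a wire for each step and a crossing for each swap, it has one region for each of these words. Sweeps
are the crossing sequences of \cite{MR12}, or pieces of the rhombic strips of \cite{ACFKL25,BBMMRV24}. A sweep can be run
backwards. It can also be turned upside down, which exchanges tops with bottoms and reverses all lists.

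We shall fill sets $Y\setminus H$, where $Y$ is a box and $H$ is a set of \emph{holes}. The \emph{sign} of an order is
that of the permutation of its short factors. If a path has $p$ steps, counting swaps shows that $\sigma\to\omega$ can
fill $Y\setminus H$ only if
\begin{equation}\label{eq:parity}
\operatorname{sgn}\sigma\cdot\operatorname{sgn}\omega=(-1)^{|Y\setminus H|-p-1}.
\end{equation}

\section{Method}\label{sec:method}
The basic construction is the reflected Gray code, which also underlies the diagrams of Venn and Edwards (see
\cite{RW05}). The \emph{sheets} of a box $S\times Z$ are the boxes $\{x\}\times Z$.

\begin{lemma}\label{lem:stack}
Let the lists $u,v$ together contain each factor of $S$ once. There are lists $u',v'$ and an enumeration $Z_1,\dots,Z_m$
of the sheets of $S\times Z$ such that any sweeps $\sigma_{i-1}\to\sigma_i$ in $Z_i$ combine into a sweep
$u\sigma_0v\to u'\sigma_mv'$ visiting the same words.

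If $v$ is empty, then $Z_1$ lies at the top of $S$, and the first $2^j$ sheets differ only in the last $j$ factors of
$u$, as do the last $2^j$ sheets. Moreover:
\begin{itemize}
\item[(a)] if $u=\alpha w$ with $\alpha$ short, the sweep ends at $w\sigma_m\alpha$, and $Z_m$ differs from $Z_1$ only in
$\alpha$;
\item[(b)] if all factors of $u$ are long, it ends at $\sigma_m\bar u$, and $Z_m$ lies at the bottom of $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $S$ is one factor, placed at the front. Sweep the top sheet. Then move the last step of $S$ past all
the steps of $Z$, which copies the current path into the next sheet down. Continue until all of $S$ is at the back. A
factor placed at the back is treated upside down. In general, treat an end factor in this way (the first one, if $u$ is
nonempty), and in its sheets use alternately the construction for the remaining factors and its reverse. That
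construction is used twice in case (a) and three times in case (b), and the claims follow by induction.
\end{proof}

Taking $Z$ to be a point, we see that every order starts a sweep filling the whole box. In particular, such sweeps lead
from $\alpha w$ to $w\alpha$ if $\alpha$ is short, and from $w$ to $\bar w$ if all factors are long. For $n=5,7$ there is
only one tiling up to rotation, so the sweep $R\to R'$ already satisfies Proposition~\ref{prop:encoding}.

\paragraph{11 curves.} If a wire $e$ crosses two wires $f,h$ in succession, we may replace
\begin{equation}\label{eq:lens}
efh\to feh\to fhe\qquad\text{by}\qquad efh\to ehf\to hef\to hfe\to fhe .
\end{equation}
This is the lens insertion of \cite{Dzo26}. It adds the two words in which $h$ is raised and $f$ is not.

For $n=11$ call the four dominoes $A,B,C,D$, write $0,1,2$ for their values $00,10,11$, and write $*$ for $01$. Build a
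sweep $ABCD\to DCBA$ by Lemma~\ref{lem:stack} with $u=A$, $v=D$. The nine sheets $B\times C$ come in the order
\[
(A,D)=(2,0),(2,1),(2,2),(1,2),(1,1),(1,0),(0,0),(0,1),(0,2)
\]
and are swept alternately $BC\to CB$ and $CB\to BC$. In each sheet we may let either the wires of $B$ or those of $C$
cross the other two wires in succession. The passages from the second sheet to the third and from the sixth to the
seventh take place along the order $BC$. So we can insert the six lenses of Table~\ref{tab:11}, at disjoint pairs of
crossings.

\begin{table}[h]
\centering\small
\begin{tabular}{lll}
\toprule
place & new words $(A,B,C,D)$ & cyclic form \\
\midrule
sheet $(1,t)$, for $t=0,1,2$ & $(1,*,0,t)$, $(1,*,1,t)$ & $(000;t)$, $(001;t)$ \\
sheet $(0,1)$ & $(0,1,*,1)$, $(0,2,*,1)$ & $(010;0)$, $(110;0)$ \\
passage $(2,1)\to(2,2)$ & $(2,*,0,1)$, $(2,*,0,2)$ & $(010;1)$, $(010;2)$ \\
passage $(1,0)\to(0,0)$ & $(0,2,*,0)$, $(1,2,*,0)$ & $(100;0)$, $(100;1)$ \\
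\bottomrule
\end{tabular}
\caption{The lenses for $n=11$. Here $(abc;t)$ is the cyclic word $1a0\,1b0\,1c0\,t$.}\label{tab:11}
\end{table}

The original 81 words represent the classes with one tromino. The only other nonconstant cyclic words of length 11 are
the 24 words $(abc;t)$, and $\tau$ pairs $(abc;t)$ with $(1-c,1-b,1-a;2-t)$. The table contains one word from each pair.
Run backwards, the sweep therefore satisfies Proposition~\ref{prop:encoding}. This proves Theorem~\ref{thm:main} for
$n=11$.

\paragraph{Large $n$: the plan.} We shall cut $\F$ into small boxes and build a thin tube that brings the wires to each
of them. The regions of the tube use up some words, which become holes in the boxes. The rest of this section shows that
parity is the only obstacle to filling a box around such holes.

From now on $n$ is large, logarithms are binary, and
\[
\eps=1/100,\qquad L=10^5,\qquad g=\lfloor n^{1/(L+4)}\rfloor,\qquad d=Lg .
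\]
The constant $L$ is chosen so that
\begin{equation}\label{eq:L}
100g\le\eps d\qquad\text{and}\qquad2^{5g}\sum_{i\le5g}\binom di\le2^{\eps d/8}.
\end{equation}
Distance between words is Hamming distance. We use Chernoff's bounds, also for sampling without replacement
\cite{AS16,JLR00}. A word is \emph{$t$-mixed} on a set of factors if at least $t$ of them are not at the top and at least
$t$ are not at the bottom.

\paragraph{Changing the order.} Sheets without holes let us rearrange the wires at will.

\begin{lemma}\label{lem:reorder}
Let $Z$ have at most $2d$ factors, at least two of them short. From any order, every order of one of the two signs can be
reached by $n$ consecutive sweeps, each filling $Z$.
\end{lemma}

\begin{proof}
Write $\sigma\sim\omega$ if two such sweeps lead from $\sigma$ to $\omega$. This relation is reflexive and symmetric, and
it preserves sign. It also passes from sublists to lists. Indeed, suppose $\sigma\to\mu\to\omega$. Apply
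Lemma~\ref{lem:stack} to the sequences $\sigma,\mu,\sigma,\mu,\dots$ and $\omega,\mu,\sigma,\mu,\dots$. The two sweeps
have the same end, so $u\sigma v\sim u\omega v$.

Let $a,b,c$ be short and let $w$ be a list of long factors. Lemma~\ref{lem:stack} gives
\[
awb\to wba\to ab\bar w,\qquad aw\to wa\to a\bar w,\qquad abc\to bca\to cab .
\]
So $ab\bar w\sim awb\sim\bar wab$ (the second relation is the first upside down), $aw\sim a\bar w$, and $abc\sim cab$. The
first two relations bring a short factor to the front and then gather the other short factors behind it. The third sorts
the long factors by prefix reversals, and the fourth sorts the short ones up to sign. Thus orders of equal sign are joined
by $O(d^2)=o(n)$ steps of $\sim$. Make one arbitrary sweep and then $(n-1)/2$ such steps.
\end{proof}

Call a family of hole sets in $Z$ \emph{passable} if there are two pairs $P,P'$ of orders, each containing both signs,
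with this property: for every $H$ in the family, each order of $P$ starts a sweep that fills $Z\setminus H$ and ends in
$P'$. By \eqref{eq:parity} the two sweeps have different ends, so $P$ and $P'$ are interchangeable. Alternating between
them in Lemma~\ref{lem:stack} gives the following.
\begin{quote}
($*$) A family of hole sets in $S\times Z$ is passable if the hole sets that its members induce on the sheets form a
passable family in $Z$.
\end{quote}

\begin{lemma}\label{lem:buffer}
In case (a) or (b) of Lemma~\ref{lem:stack}, let $Z$ be as in Lemma~\ref{lem:reorder} and let $S$ have at least $2\log n$
factors. Suppose that every word of $H\subseteq S\times Z$ is $(2\log n)$-mixed on $S$, and that $H$ induces a passable
family on the sheets. Then for all orders $\sigma,\omega$ of $Z$ allowed by \eqref{eq:parity}, a sweep
$u\sigma\to u'\omega v'$ fills $(S\times Z)\setminus H$.
\end{lemma}

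\begin{proof}
The first $n$ and the last $n$ sheets contain no holes. Use the first $n$ to get from $\sigma$ into $P$, and alternate
between $P$ and $P'$ in the middle. Use the last $n$ to reach either $\omega$ or $\omega$ with two short factors
exchanged. The second outcome contradicts \eqref{eq:parity}.
\end{proof}

\paragraph{Passing a hole.}
\begin{lemma}\label{lem:hole}
Let $W$ have at most $d$ factors, all short or all long, and let $y\in W$ be $(\log^2n)$-mixed. Let $Q$ consist of two
short factors. Then the subsets of $\{y\}\times Q$ form a passable family in $W\times Q$.
\end{lemma}

\begin{proof}
First consider a box with four short factors $z,a,b,c$ and a word $y$ that is not at a pole of $a,b,c$. Name these so that
$b,c$ are at the same end in $y$, and assume by symmetry that $z$ is at the bottom. In the cube on $a,b,c$, any cyclic
shift of an order is reached by a sweep filling the cube. One of
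\[
bac\to bca\to cba\to cab,\qquad bac\to abc\to acb\to cab
\]
fills the cube except for $y$. So we can traverse the two sheets of $z$ by $abc\to cab\to bac$ or $acb\to bac\to cab$,
omitting $y$. We can also traverse them by $abc\to bca\to cab$ or $acb\to cba\to bac$, omitting nothing. Hence
$\{\emptyset,\{y\}\}$ is passable in this box. If the factors of $W$ are short, the lemma follows from ($*$).

If they are long, we shorten four of them. Write the box as $F\times S\times Z$, where $F$ is one long factor, $S$ is a
set of $4\lceil\log n\rceil$ long factors on which $y$ is $(2\log n)$-mixed, and $Z$ includes $Q$. Let $F'$ be a step of
$F$ containing the value of $y$. We claim that the family is passable if the corresponding family in $F'\times Z$ is.

By symmetry let $F'$ be the upper step and $f$ the lower one. Fix two orders of $Z$ of opposite signs, and let $\sigma$ be
either of them. Lemma~\ref{lem:buffer}, upside down, gives a sweep $F'\sigma S\to\bar S\omega F'$ that fills
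$F'\times S\times Z$ except for the holes, with $\omega$ again one of the two orders. Move $f$ past $\bar S\omega$. Then
sweep the bottom sheet of $F$, which has no holes, by a sweep chosen once for each $\omega$. The two possible final orders
have opposite signs, and the claim follows.

Apply the claim four times, with disjoint sets $S$. Choose the four factors so that $y$ is at the bottom of one of the new
short factors and at the top of another. Now ($*$) and the first paragraph finish the proof.
\end{proof}

\paragraph{Filling a cell.} A \emph{cell} is a box with $d$ \emph{ordinary} factors, all short or all long, and $L$
further short factors, called \emph{spare}. A set of words is \emph{sparse} if each subset of diameter at most $3\eps d$
has at most $n^3$ elements, and each subset of diameter at most $30L$ has at most $d^{1/4}$ elements. A \emph{striped list
of level $\ell$} has the form
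\[
G_1\beta_1G_2\beta_2\cdots\beta_{\ell-1}G_\ell ,
\]
where each \emph{group} $G_i$ is a list of $g$ ordinary factors and each \emph{separator} $\beta_i$ is spare.

\begin{proposition}\label{prop:fill}
Let $\alpha\pi$ be an order of a cell $X$, with $\alpha$ spare and $\pi$ striped of level $L$. Let $H\subseteq X$ be sparse,
of even size, and at distance more than $3\eps d$ from the path $\alpha\pi$. Then a sweep $\alpha\pi\to\pi\alpha$ fills
$X\setminus H$.
\end{proposition}

\begin{proof}
The \emph{joints} of a striped list are the assignments to its ordinary factors with the first $j$ groups at the top and
the rest at the bottom, for $0\le j\le\ell$. The list is \emph{$t$-safe} in a box if every hole in the box differs from
every joint in at least $t$ ordinary factors outside any four groups. We prove the following for $5\le\ell\le L$, every
fixed $c>0$ and large $n$.
\begin{quote}
Let $\alpha\pi$ and $\pi'\alpha$ be orders of a sub-box $Y$ of $X$ that satisfy \eqref{eq:parity}. Let $\pi,\pi'$ be
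striped of level $\ell$ and $cd$-safe in $Y$, with the same first group and first separator. Then a sweep
$\alpha\pi\to\pi'\alpha$ fills $Y\setminus H$.
\end{quote}
The proposition is the case $\ell=L$. There $\pi$ is $g$-safe by \eqref{eq:L}, and \eqref{eq:parity} says that
$|X\setminus H|$ is even.

\emph{The case $\ell=5$.} There are at most $n^3$ holes in $Y$, and each is $cd$-mixed on every group. Choose at random two
disjoint sets $S,U$ of $w=\lfloor\sqrt d\rfloor$ ordinary factors outside $G_1$. With high probability every hole is
$\Omega(w)$-mixed on both. A given set of $14L$ factors lies in $S\cup U$ with probability $O(d^{-7L})=o(n^{-6})$. So we may
also assume that two holes which agree on all ordinary factors outside $S\cup U$ are at distance at most $30L$.

Let $Q$ consist of two separators, and consider one sheet parallel to $S\times U\times Q$. It has at most $d^{1/4}$ holes,
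and they agree on all but $o(w)$ factors of $U$. By Lemma~\ref{lem:hole} and ($*$), they induce a passable family on the
sheets $U\times Q$. Lemma~\ref{lem:buffer} therefore applies to $S\times U\times Q$. Since it allows all $\sigma$ and
$\omega$ of the right parity, the hole sets of \emph{all} sheets parallel to $S\times U\times Q$ form one passable family.
Now apply ($*$), and then Lemma~\ref{lem:buffer} with $u=\alpha G_1$.

\emph{The case $\ell>5$.} Write $\pi=B\beta\sigma$ and $\pi'=B\beta\omega$. We use Lemma~\ref{lem:stack}(a) with
$u=\alpha B$. The number $m$ of sheets is even, and we seek sweeps
\[
\beta\mu_0\to\mu_1\beta\to\beta\mu_2\to\dots\to\beta\mu_m,\qquad\mu_0=\sigma,\quad\mu_m=\omega .
\]
The induction hypothesis and its upside-down version provide them under three conditions:
\begin{itemize}
\item $\mu_{i-1}$ and $\mu_i$ share their first group and separator for odd $i$, and their last group and separator for
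even $i$;
\item both are $\Omega(d)$-safe in $Z_i$;
\item \eqref{eq:parity} holds in each sheet.
\end{itemize}
Exchanging two inner separators of $\mu_i$ changes its sign and does not affect the first two conditions. So we can arrange
\eqref{eq:parity} in $Z_1,\dots,Z_{m-1}$ successively, and it then holds in $Z_m$ because it holds in $Y$.

Let $E$ be the first group of $\sigma$ and $E'$ the last group of $\omega$. Among the ordinary factors of a sheet, choose a
random group $G'$ disjoint from $E$, and then a random group $G$ disjoint from $E'\cup G'$. Let the first and last groups be
$E,G'$ in $\mu_1$, be $G,G'$ in $\mu_2=\dots=\mu_{m-2}$, and be $G,E'$ in $\mu_{m-1}$. In each of these three lists arrange
the remaining ordinary factors at random. There are at least four separators, so they can be placed as the first condition
requires. It remains to check safety. Since $B$ is at the top in $Z_1$ and $Z_m$, the lists $\sigma$ and $\omega$ inherit
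it from $\pi$ and $\pi'$.

Call a hole \emph{near} if it differs from a pole of $Y$ in at most $\eps d/2$ ordinary factors. There are at most $2n^3$
near holes. By safety, each is $cd$-mixed outside $B\cup E$ and outside $B\cup E'$. With high probability each is therefore
$\Omega(d)$-mixed on every randomly chosen group. This suffices for a list with five random groups. The only other lists are
$\mu_1$ and $\mu_{m-1}$ when $\ell=6$. A hole in $Z_1\cup Z_2$ has all but at most one factor of $B$ at the top. Safety of
$\pi$, with its last four groups ignored, then makes the hole $(cd-1)$-mixed on $E$ as well. The same argument applies to
$E'$ in $Z_{m-1}\cup Z_m$.

Finally we show that, with high probability, every other hole differs from each joint of the three lists in more than $5g$
factors. Fix the end groups and let $M$ be the set of the remaining ordinary factors. A joint raises a uniformly random
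$j$-subset of $M$. Unless $\eps d/4\le j\le|M|-\eps d/4$, only near holes can come within $5g$ factors of it. So let $j$ be
in this range, and call a $j$-subset \emph{bad} if, on $M$, it differs from some hole in at most $5g$ factors.

Join two $j$-subsets if one arises from the other by exchanging $q=\lfloor\eps d/8\rfloor$ elements. This graph is regular
of degree at least $4^q$. The holes responsible for the bad neighbours of one vertex differ pairwise in at most
$4q+13g\le\eps d$ ordinary factors, so there are at most $n^3$ of them. By \eqref{eq:L}, each vertex has at most
$n^32^{\eps d/8}=o(4^q)$ bad neighbours. Hence the proportion of bad subsets is $o(1)$. There are $O(1)$ joints, and the
proof is complete.
\end{proof}

\section{Large primes}\label{sec:large}
\paragraph{The cells.} Call a box \emph{rich} if it has at least $2d$ short factors, or at least $L$ short factors and a
run of $2d$ long factors. A half-box with at least $L$ short factors is rich: if it has fewer than $2d$, its longest run
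has length at least $n/(5d)$.

We subdivide the other $n^{O(1)}$ half-boxes. Let $Y$ be a box with fewer than $L$ short factors and a run of length at
least $(2d+1)k$. Choose a \emph{corner} $z$, that is, a value $00$ or $11$ for each long factor. The words of $Y$ with these
values form a \emph{leftover cube}. Divide the long factors into $2d+1$ classes, each containing a run of length $k$. The
\emph{support} of a word is the set of classes on which it differs from $z$.

The supports other than the empty and the full one can be matched in pairs $\{A,A\cup\{i\}\}$. Indeed, a cube of odd
dimension minus its poles $b,t$ has a perfect matching. To add two dimensions, match the layer $10$ along one direction,
use induction in the other three layers, and add the edges $\{t00,t01\}$ and $\{b01,b11\}$.

In the words with support $A$ or $A\cup\{i\}$, class $i$ is unrestricted. Split these words according to the first factor
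that differs from $z$ in each class of $A$. Such a factor has two adjacent values left and becomes short. Since
$A\ne\emptyset$, we obtain boxes with more short factors than $Y$ and with a run of length $k$. The full support splits in
the same way into boxes with more than $2d$ short factors.

Repeat this for each new box with fewer than $L$ short factors; each box yields at most $n^L$ of these. There are at most $L$
rounds, and $d^{L+1}=o(n)$, so the runs stay longer than $2d$. This partitions $\F$ into rich boxes and $n^{O(1)}$ leftover
cubes. The corners will be chosen below, and the shape of the partition does not depend on them.

A \emph{window} is a set of $d$ short factors or a run of $d$ long factors. In each rich box choose a window and $L$ other
short factors, and fix the remaining factors in all possible ways. This cuts it into cells.

\paragraph{The valves.} To correct parities we keep some optional lenses in reserve, as in the absorbing method
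\cite{RRS06}. A \emph{valve} consists of a box $V$ with $x_{-1}x_0x_1=100$ whose factors form a window, and a fixed
coordinate $e\notin\{-1,0,1\}$ of $V$. The tube will select a word $x\in V$ and offer a lens that adds $x$ and $x\oplus e$.
If these words are equivalent to words in cells, the valve \emph{joins} those cells.

For any two cells $X$ and $X\oplus e$ of the same rich box, we take a valve with $V\subseteq X$. Call a tiling \emph{final}
if it has at most two dominoes and they are consecutive. There is one such tiling up to rotation, and it gives a single
half-box, which is rich. Every other rich box $Y$ gets one more valve, as follows.

Suppose first that the tiling of $Y$ has three consecutive dominoes. Choose three factors of $Y$ in one stretch of
consecutive dominoes, so that the other factors still contain a window. (If $Y$ is a half-box or has a run of length $2d$,
take the end of a longest run. Otherwise $Y$ has $2d$ short factors and at most $L$ stretches, and the pigeonhole principle
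applies.) Fix the outer two at $10$ and the middle one at $00$ or $11$, and let $e$ turn the middle one into $01$. Cutting
inside this $01$ divides the part of the word spanned by the three factors into two parts of odd length. Each begins with
$1$ and ends with $0$, so each factors into blocks. Thus $x\oplus e$ has more trominoes than $x$.

Otherwise $Y$ is a half-box with at least $n/7$ trominoes. A single flip, $1a0\,00\to1a\,100$ or $11\,1a0\to110\,a0$,
exchanges a domino with an adjacent tromino. Let $e$ perform the first exchange in a shortest sequence that makes the
dominoes consecutive. Fix the value of an uninvolved tromino, and apply the element of $\Gamma$ that takes it to $100$ on
$(-1,0,1)$. In both cases $V$ is obtained by fixing all remaining factors outside a window.

Every rich box is now connected internally, and its last valve leads closer to the final tiling. So the valves connect all
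cells, whichever words $x$ are selected, provided that no $x\oplus e$ is equivalent to a word of a leftover cube.

The tube will have a \emph{station} for each leftover cube, each cell and each valve. The leftover cubes come first, in the
order of their creation. Each station has a box $V$ whose factors form a window. For a cell, $V$ is obtained by fixing the
spare factors. For a leftover cube, $V$ is obtained from one of its words by freeing a run of $d$ long factors of the box it
was cut from. Each word lies in $O(n)$ of the boxes $V$ of cells and valves.

\paragraph{The random tube.} Regard the half-sector as a cylinder closed at its far end by a cap. The cylinder has an
angular coordinate $\varphi\in\mathbb R/2\pi\mathbb Z$ and a vertical coordinate, \emph{time}. At each time wire $i$ has an
angle $\theta_i$ and appears as two \emph{lines}, at $\theta_i$ and $\theta_i+\pi$, with $x_i=1$ on the arc
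$(\theta_i,\theta_i+\pi)$. A cross-section is thus an isometric cycle of the cube; such cycles are also nested in
\cite{BGMV25}. The angles are prescribed at integer times, the \emph{junctions}, and all random choices below are
independent.
\begin{itemize}
\item At junction $0$, the boundary of the half-sector, both wires of $D_j$ have angle $\pi j/(s+1)$. At junction $1$ they
share a uniformly random angle.
\item Then come two \emph{relays}, the first station, two relays, the next station, and so on, ending with two relays. At a
relay each wire has a uniformly random angle. (Routing through random intermediate points is an idea of Valiant and Brebner
\cite{VB81}.)
\item At a station put $I=[-d/n,d/n]$. A wire outside the window gets an angle that is uniform among those giving it its
value in $V$ throughout $I$. Each factor of the window gets an angle uniform in $I\cup(I+\pi)$, shared by its wires. For a
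leftover cube, the choice between $I$ and $I+\pi$ is instead made so that the window has the values $z$ just before $I$.
\end{itemize}
In the \emph{segment} between two junctions each angle moves linearly, by a \emph{displacement} in $(-\pi,\pi]$. Cover each
segment by a fixed grid of $O(n^2)$ rectangles with sides at most $1/n$. The labels at the grid points, in the picture just
described, are the \emph{test labels} of the segment.

\paragraph{Layers and the cap.} Two lines that bend at a junction may cross twice and repeat a label. We prevent this, and
serve the stations, by altering $O(1)$ wires in each segment.

Give junction $1$ and each station two wires as \emph{wipers}. They lie outside the window and the extra wires used below,
and consecutive pairs are disjoint. A relay uses the wipers of the nearest of these junctions. At a junction, its wipers get
angles congruent to $\pi/4$ and $3\pi/4$ modulo $\pi$. In both adjacent segments their displacements are taken in
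$[2\pi,4\pi)$. If an adjacent relay has different wipers, those get angle $0$ here. The wipers of junction $1$ come from
different dominoes, and in the first segment these two dominoes move with them.

Cut the cylinder at every junction except $0$ and insert a \emph{layer}. In it the two wipers turn at constant speed through
$+\pi$, and all other lines are vertical. At a station, choose among the four allowed pairs of wiper angles so that, halfway
through the layer, the wipers have their values in $V$ on $I$. There we insert a small rectangle containing a sweep. Its
extra wires, those not in the window, are moved to $I$ at this junction. The bottom of each factor is its value just before
$I$.
\begin{itemize}
\item For a leftover cube, its wires are placed just before the window, and the sweep fills the cube.
\item For a cell, the spare wires are placed so that the order along $I$ is $\alpha\pi$ with $\pi$ striped. For now the sweep
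just moves $\alpha$ across $\pi$.
\item For a valve, let $x\in V$ have its window at the bottom. The wire $e$ and two further wires $f,h$ are placed just
before the window, with bottom pole $x\oplus h$. The sweep is one of the two in \eqref{eq:lens}. The longer one adds $x$ and
$x\oplus e$, and the valve is then \emph{open}.
\end{itemize}
Perturb the lines very slightly so that all crossings are double, the dominoes $D_j$ never take the value $01$ in the first
segment, and long window factors pass through $10$ on $I$. The boundary orders are then $R$ and $R'$, and all labels in the
first segment lie in $\F$.

To close the tube, give three wires other than wipers the angles $0,2\pi/3,4\pi/3$ at both of the last two relays. Their arcs
cover the circle throughout the last segment. After the last layer, shrink these three arcs to their midpoints, one after
another, while all other lines stay vertical. Then join the remaining wires in the cap so that any two cross once. Do this by
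reversing their order on a half-circle recursively: reverse each half of the list, then cross the two halves in a grid. Every
region of the cap has $O(\log n)$ sides, since only the two outer regions keep growing, by one side per level. We count the
cap as a final segment, whose test labels are its labels.

The result is a half-sector. Assign each layer to the following segment, except that the last layer and the shrinking are
assigned to the segment before them. Each segment, with what is assigned to it, has $O(n^2)$ labels.

\begin{proposition}\label{prop:tube}
The corners and angles can be chosen so that the following holds when all valves are open.
\begin{itemize}
\item[(a)] Distinct regions have inequivalent labels.
\item[(b)] For each cell $X$, let $H_X$ be the set of its words that are equivalent to a label and do not lie on the paths
$\alpha\pi$, $\pi\alpha$ of its station. Then $H_X$ is sparse and at distance more than $3\eps d$ from these paths.
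\end{itemize}
\end{proposition}

\begin{proof}
At first let the corners be uniformly random as well.

\emph{Step 1: consecutive segments.} For two consecutive segments, the following hold with probability $1-n^{-\omega(1)}$.
The first two statements do not concern the cap.
\begin{itemize}
\item[(T1)] Before the alterations, each grid rectangle meets at most $\log n$ lines.
\item[(T2)] Grid points at distance $\delta\ge(\log^2n)/n$ on the cylinder (without layers) have test labels at distance
$\Omega(\delta n)$.
\item[(T3)] If $u,v$ are test labels, not both from the first segment, and $1\ne\gamma\in\Gamma$, then $u$ and $\gamma v$ are
at distance more than $4\eps d$.
\end{itemize}
Group the wires into \emph{strands}: two wires form a strand if they are required to share an angle at one of the three
junctions, and every other wire is a strand by itself. Strands move independently. Take as \emph{base} the earliest of the
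three junctions that is not a relay. The two displacements of a wire are uniform, and independent of each other and of its
base angle. The expected number of strands whose base angle, modulo $\pi$, lies in a given arc of length $a$ is at least
$\Omega(na)-2$ and at most $O(na)+2$.

Given its displacements, a wire meets a grid rectangle only if its base angle lies in an arc of length $O(1/n)$ modulo $\pi$.
This gives (T1). Next take two points with angles $\varphi,\varphi'$, and let $\Delta$ be the motion of the wire between
their times. The wire has different values at the two points exactly when its base angle, modulo $\pi$, lies in an arc of
length $\|\varphi-\varphi'-\Delta\|$, where $\|\cdot\|$ is the distance to $2\pi\mathbb Z$. This length has expectation
$\Omega(\delta)$. Indeed, if the time difference is below $\delta/20$, the term $\varphi-\varphi'$ dominates; otherwise
$\Delta$ has density $O(1/\delta)$. Chernoff's bound, with one wire from each strand, gives (T2).

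For (T3), we may assume that $u$ is not from the first segment. Then there are $d$ strands on each of whose wires $u$ has a
uniform bit: those of the window if its segment touches a station, and any strands otherwise. All but two of them contain a
wire $i$ such that $(\gamma v)_i$ is determined by a coordinate outside the strand. Each strand takes part in at most three of
the resulting comparisons of $u_i$ with $(\gamma v)_i$. So $(d-2)/5$ of the comparisons involve disjoint strands and are
independent fair coins, and (T3) follows. For the cap, first condition on the angles modulo $\pi$ at the last relay. The bits
of the unaltered wires are still independent and uniform, and the same argument applies.

By (T1), the label at any point is within distance $2\log n$ of the test label at an adjacent grid point. In a layer this
holds for both neighbouring segments other than the cap.

\emph{Step 2: distant segments.} Call words $u,v$ \emph{close} if there are words $u',v'$ within distance $2\log n$ of them
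that are equivalent to each other, or equivalent to two words of one cell at distance at most $3\eps d$. A cell has at most
$3d$ free coordinates, so a word is close to at most $n^{O(\log n)}2^{d/4}\le2^{d/2}$ words. We want:
\begin{itemize}
\item[(T4)] Test labels of segments that are neither equal nor consecutive are not close.
\end{itemize}
Call the first segment that touches the station of a cell or valve, and all later segments, \emph{late}. There are
$n^{O(1)}$ other segments, which we call \emph{early}. Take two nonconsecutive early segments. Given the earlier one, each
test label of the later one has $d$ independent uniform bits, coming from a relay or from a fresh corner. So the probability
that it is within distance $4\eps d$ of a word equivalent to a test label of the earlier one is $2^{-\Omega(d)}$. By
averaging, we can now fix the corners so that the failure probabilities of (T1)--(T4) among early segments have sum $o(1)$.
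This fixes the cells. For pairs that include a late segment, the bounds of Step 1 hold for every choice of corners.

We claim that, for each word $v$,
\begin{equation}\label{eq:load}
\sum_{\text{late segments}}\Pr(v\text{ is a test label of the segment})\le n^{O(1)}2^{-d}.
\end{equation}
Between two relays, and in the cap, a test label equals $v$ with probability $O(2^{-n})$, and there are $O(n2^{n-d})$ such
segments. For the segments just before, or just after, a station, fix the grid point. Outside the window, its label arises
from the fixed bits of $V$ by independent flips with a probability $p$ that does not depend on the station. Let $K(x,v)$ be
the probability that such flips turn $x$ into $v$, so that $\sum_xK(x,v)=1$. For a window of short factors, the label equals
$v$ with probability $2^{-d}\sum_{x\in V}K(x,v)$. Each $x$ lies in $O(n)$ boxes $V$, so these stations contribute
$O(n2^{-d})$. There are at most $n$ windows that are runs. On such a window the label agrees with $v$ with probability at most
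$2^{-d}$, and the same summation over the other coordinates gives $O(n2^{-d})$ for each window. This proves \eqref{eq:load}.

Take as bad events the failure of (T1)--(T3) for two consecutive segments and the failure of (T4) for any other pair.
Nonconsecutive segments are independent. By \eqref{eq:load} and the bound $2^{d/2}$, the bad events involving any one segment
have total probability $o(1)$. Each bad event depends on at most four junctions. The Lov\'asz local lemma says that all bad
events can be avoided if, for each one, the events sharing a variable with it (itself included) have total probability at most
$1/4$ \cite{AS16}. So we can fix angles satisfying (T1)--(T4).

\emph{Step 3: proof of (a).} Suppose that two points have labels $u$ and $v=\gamma u$. By (T4) they belong to equal or
consecutive segments. Then $\gamma=1$, by (T3) or because both labels lie in $\F$. We must show that the points lie in the same
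region.

Suppose first that neither is in the cap. By (T2), they are at distance $o(1)$ once the layers are collapsed. The two lines of
a wire are always about $\pi$ apart. If both points are in one segment, outside the layers, then no line separates them. The
lines there are straight, so the points share a region.

Otherwise they lie in a strip of small constant width $\eta$ that crosses one layer and extends for time $\eta$ into the
adjacent segments. At the last layer, the shrinking takes the place of the later segment. Choose the strip so that it contains
$I$ or misses it. Relative to the wipers, the strip covers an angle $\pi+O(\eta)$. So the wiper lines cut it into at most four
\emph{bands}, with different values of the two wiper bits, and both points lie in one band. No band meets both segments. If the
strip contains a station rectangle, then the earlier segment, the rectangle and the later segment lie in three different bands.

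In the band of the rectangle, all lines outside the rectangle are vertical. Distinct regions there have distinct labels, because
a sweep repeats no word. In any other band, each line appears as a single arc, because a wiper turns faster than every line it
meets in the strip. Any two of these arcs cross at most once, since they are straight in the one segment and vertical in the
layer. Both statements also hold for the three shrinking wires: they move one at a time, and their initial angles are far from
the final angles of the wipers. Finally, in a disc cut by arcs that pairwise cross at most once, distinct regions are separated
by an arc. So the two points share a region.

The same fact shows that the regions of the cap have distinct labels. These labels vanish on the three shrinking wires. A point
assigned to the preceding segment has this property only if it lies above all three shrunken arcs, and then its region extends
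to the cap. This proves (a).

\emph{Step 4: proof of (b).} Let $u,u'$ be labels such that $\gamma u$ and $\gamma'u'$ lie in $X$ at distance at most $3\eps d$.
As in Step 3, they come from equal or consecutive segments, and $\gamma=\gamma'$. So a subset of $H_X$ of diameter at most
$3\eps d$ is the image of a set of labels from three segments, and has $O(n^2)$ elements.

Now consider labels from one segment that are pairwise within distance $30L$. By (T2) they occur in a disc of radius
$O((\log^2n)/n)$. By (T1) this disc meets $O(\log^5n)$ lines, so it carries $O(\log^{10}n)$ labels. Layers multiply this by
$O(1)$, as only $O(1)$ wires change in them. In the cap, as in any pseudoline arrangement, regions whose labels are at distance
$k$ are joined by a walk of $k$ steps; this gives $(\log n)^{O(1)}$ labels. Hence $H_X$ is sparse.

Finally let $\gamma u\in X$ be within distance $3\eps d$ of one of the two paths. The words of the paths are labels in the layer
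of the station. So $\gamma=1$, and $u$ belongs to one of the two segments at the station. By (T2), $u$ occurs at distance $o(1)$
from $I$ and from that junction. It has the wiper bits of $X$, so it occurs in the band of the rectangle. It also has the other
fixed bits of $X$, so no vertical line outside the rectangle's wires separates it from the rectangle. Thus $u$ lies on one of the
two paths.
\end{proof}

\paragraph{The closing step.} Take the half-sector of Proposition~\ref{prop:tube}. Call a word of $\F$ \emph{missing} if it is
equivalent to no label. All words of leftover cubes are labels. So all missing words lie in cells, and by (a) the valves connect
the cells.

Two wires cross an odd number of times exactly when they belong to different dominoes $D_j$. There are $4\binom s2$ such pairs, so
the number of crossings is even. By Euler's formula the number of regions is $1+2s$ plus the number of crossings, which is odd.
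Since $|\F|$ is odd, the number of missing words is even.

Closing a valve adds one missing word to each of the two cells it joins. Working inwards from the leaves of a spanning tree, we can
therefore close valves so that every cell has an even number of missing words. A cell $X$ has even size, and so does the union of
its two paths. The words of $X$ that are neither missing nor on these paths thus form a subset $H\subseteq H_X$ of even size.

Proposition~\ref{prop:fill} gives a sweep $\alpha\pi\to\pi\alpha$ filling $X\setminus H$. Put it into the rectangle of the station.
This adds one region for each missing word of $X$ and changes no other label. When all cells have been treated, every class is
represented exactly once, and Proposition~\ref{prop:encoding} completes the proof of Theorem~\ref{thm:main}. \qed

\section{Properties}\label{sec:properties}
Dzoba's runs kept producing new diagrams \cite{Dzo26}. For large primes the supply is doubly exponential, even with the extra
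symmetry.

\begin{proposition}
For large primes $n$ there are at least $2^{2^{n-o(n)}}$ pairwise non-isomorphic simple polar-symmetric $n$-Venn diagrams.
\end{proposition}

\begin{proof}
There are $N=2^{n-o(n)}$ cells, and each is joined to at least $d-L\ge4$ others in its rich box. Switching all valves on a cycle
preserves the parities. So at least $2^N$ settings of the valves can be used in the closing step. The setting can be read from the
labelled diagram, since the regions reached in \eqref{eq:lens} by raising $f$ and by raising $e,f$ are adjacent exactly when the
valve is closed. An isomorphism class contains at most $2^nn!$ labelled dual graphs.
\end{proof}

The symmetry in Theorem~\ref{thm:main} is close to the most that is possible. Mamakani and Ruskey conjectured that a simple symmetric
diagram with $n>3$ cannot also have a mirror symmetry in the plane \cite{MR12}. The next proof confirms this for $n\equiv1\pmod4$.

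\begin{proposition}
A simple symmetric Venn diagram on the sphere with $n\ge7$ curves is preserved by at most $2n$ rotations. If it is preserved by an
orientation-reversing isometry, then $n\equiv3\pmod4$.
\end{proposition}

\begin{proof}
A finite group of isometries that contains a rotation of order $n\ge7$ preserves its axis. Each curve contributes at most one side to
a region \cite{CHP96}, so each of the two polar regions has exactly one side on each curve. Hence only $n$ rotations fix the poles,
which proves the first claim.

Suppose that a reflection fixes the poles. Number the curves so that it maps $i$ to $-i$, and put $m=(n-1)/2$. The mirror passes once
through each region with $x_i=x_{-i}$ for all $i$, and through no other region. Between two such regions it crosses either curve $0$
or a crossing of two curves $i,-i$. It meets curve $0$ exactly twice, on the sides of the polar regions. So the $2^m$ such regions
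with $x_0=0$ form a Hamilton path between antipodal vertices of an $m$-cube. The length $2^m-1$ of this path has the parity of $m$,
so $m$ is odd.

Suppose that an orientation-reversing symmetry exchanges the poles. Its $n$th power is an involution commuting with the rotation, so
it maps each curve to itself and exchanges its two sides. A fixed point would lie on all the curves, so this involution is the
antipodal map. Half of one curve then crosses any other curve an odd number of times. There are $2^n-2$ crossings in all, so
$\binom n2$ is odd.
\end{proof}

\section*{Tool and computational resource disclosure}
This note was written by an AI system. The constructions use no computer search, and the proofs have not been machine-checked. The
11-curve diagram can be checked by hand from Table~\ref{tab:11}.

\end{document}
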